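\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Nonlinear wave equation and Loewner chains]{Nonlinear wave equation,\\ Loewner chains,\\ and the scattering of Veronese webs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{section}{-1}

\begin{abstract}
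The integrability condition of a real $3$-dimensional Veronese web is a quasilinear wave equation in two space dimensions. We find the behavior at infinity of its solutions for smooth localized Cauchy data of arbitrary size. The solutions decay at the rate of free waves and scatter.

The scattering operator is computed exactly. The twistor transform attaches a plane curve to each direction of propagation. Up to an explicit factor, the incoming and the outgoing radiation in this direction are the Loewner driving functions of the curve, traversed in the two opposite senses.

Every smooth compactly supported incoming wave occurs. The equation has a positive scale-invariant conserved energy, which equals an average of the Loewner energies of the curves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The unit disc, the unit circle and the upper half-plane are denoted by $\D$, $\T$ and $\HH$. A function of $\lambda=e^{i\theta}$ is also written as a function of $\theta$, even for complex $\theta$, and a prime on it means $\partial_\theta$. Put $\jb{\xi}=1+|\xi|$. ``Smooth'' means $C^\infty$. The sign $\lesssim$ hides a constant which may depend on the Cauchy data, or on the family of curves, under consideration.

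Our subject is the real equation
\begin{equation}\label{abc}
Aw_xw_{yz}+Bw_yw_{xz}+Cw_zw_{xy}=0,\qquad A+B+C=0,\quad ABC\ne0,
\end{equation}
now known as the dispersionless Hirota equation. Zakharevich \cite{Z} obtained it as the integrability condition of a Veronese web, and reduced its local complex-analytic theory to a nonlinear Riemann problem. Over $\R$ one expects more of a method of integration. It should tell what becomes of an arbitrary wave as $t\to\pm\infty$, and express the outgoing wave through the incoming one. We do both.

First choose coordinates. Write $(x_1,x_2,x_3)=(x,y,z)$, $\partial_j=\partial/\partial x_j$, and $(A_1,A_2,A_3)=(A,B,C)$. Since $AB+BC+CA<0$, we may multiply \eqref{abc} by a constant so that $\sum 1/A_j=1$. For $m=(t,p)\in\R\times\C$ put
\[
\ell_m(\lambda)=t-\tfrac12(\bar p\lambda+p/\lambda).
\]
Identify $\R\times\C$ with $\R^3$ by $x_j=\ell_m(\theta_j)$, where $\theta_j=2\pi j/3$, $j=1,2,3$. Then $t=(x+y+z)/3$, and
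\[
\ell_m=\sum_{j=1}^3L_jx_j,\qquad L_j(\theta)=\tfrac13\bigl(1+2\cos(\theta-\theta_j)\bigr).
\]
The vector $(L_1,L_2,L_3)$ runs over the circle $\sum L_j=1$, $\sum_{j<k}L_jL_k=0$. Hence $L_j(\theta_4)=1/A_j$ for some fourth point $\theta_4$. The function
\[
w^0=\ell_m(\theta_4)=x/A+y/B+z/C
\]
solves \eqref{abc}, and the linearization at $w^0$ is the free wave equation $u_{tt}=\Delta_pu$. Any linear function with non-zero coefficients becomes $w^0$ after a rescaling of the axes. We will also need the function
\begin{equation}\label{kappa}
\kappa(\theta)=\prod_{k=1}^3\sin\frac{\theta_k-\theta_4}2\Bigm/\prod_{k=1}^4\sin\frac{\theta-\theta_k}2 .
\end{equation}

\begin{definition}
Call $w$ \emph{positive} if the three functions $a_j=A_j\partial_jw$ are positive. \emph{Localized Cauchy data} are smooth values of $(w,w_t)$ on the plane $N=\{t=0\}$ which give $a_j>0$ on $N$, and agree with those of $w^0$ for $|p|\ge R$, with some $R$.
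\end{definition}

For such data positivity is just the non-degeneracy condition $w_xw_yw_z\ne0$ of \cite{Z}. There is no restriction on size.

\begin{definition}\label{defrad}
Say that $w$ has the \emph{outgoing} and \emph{incoming radiation fields} $F^+(\theta,s)$ and $F^-(\theta,s)$ if at the points $m=(s\pm r,\pm re^{i\theta})$
\[
\sqrt{2r}\,\partial_j(w-w^0)\to L_j(\theta)F^\pm,\qquad
\sqrt{2r}\,\partial_j\partial_kw\to L_j(\theta)L_k(\theta)\,\partial_sF^\pm
\]
as $r\to\infty$, locally uniformly in $(\theta,s)\in\T\times\R$.
\end{definition}

Thus $F^\pm=\lim\sqrt{2r}\,(w_t-1)$. Both fields describe waves which travel in the direction $e^{i\theta}$.

\begin{definition}\label{defadm}
An \emph{admissible family} of curves $\Gamma_\theta=\gamma(\theta,\R)$ is given by a smooth map $\gamma\colon\T\times\R\to\C$ such that every $\gamma(\theta,\cdot)$ is an embedding, $\gamma(\theta_j,\sigma)=\sigma$ for $j=1,\dots,4$, and for all $k,l\ge0$
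\begin{equation}\label{symbol}
|\partial_\theta^k\partial_\sigma^l(\gamma-\sigma)|\lesssim\jb\sigma^{-1/2-l}.
\end{equation}
\end{definition}

\begin{definition}\label{defdr}
Fix $\theta$ and $s\in\R$. Let $g_s^+$ be the conformal map of $\HH$ onto the complement in $\C$ of a half-curve $\gamma(\theta,[\sigma,\infty))$, and let $g_s^-$ be the one onto the complement of a half-curve $\gamma(\theta,(-\infty,\sigma])$. In each case the half-curve and the map are fixed by the condition
\[
g_s^\pm(\nu)=\pm\nu^2+s+o(1),\qquad\nu\to\infty .
\]
The \emph{driving function} $W^\pm(\theta,s)$ is the real point which $g_s^\pm$ sends to the tip of the half-curve.
\end{definition}

In Section \ref{sinf} we check that these maps exist, are unique, and satisfy the Loewner equation
\begin{equation}\label{loewner}
\partial_sg_s^\pm=\pm\frac{\partial_\nu g_s^\pm}{2(\nu-W^\pm)}.
\end{equation}
So $W^+$ and $W^-$ are the usual driving functions of one curve, drawn starting from its two different ends. The usual Loewner time is $\mp s/4$.

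Here is the main result.

\begin{theorem}\label{main}
Given localized Cauchy data, let $w$ be the positive solution of \eqref{abc} with these data. It is smooth on all of $\R^3$, and there is an admissible family $\Gamma_\theta$ such that:
\begin{enumerate}
\item $|\partial(w-w^0)|+|\partial^2w|\lesssim\jb t^{-1/2}\jb{|t|-|p|}^{-3/2}$.
\item The solution has radiation fields, and
\[
F^+=\kappa W^+,\qquad F^-=\kappa W^-.
\]
At the four poles of $\kappa$ the products extend by continuity.
\item There are free waves $u^\pm$ such that the first and second derivatives of $w-w^0-u^\pm$ at time $t$ tend to $0$ in $L^2(\R^2)$ as $t\to\pm\infty$.
\item Either of the fields $F^\pm$ determines $w$. For $\theta\ne\theta_1,\dots,\theta_4$ the function $F^-(\theta,\cdot)$ alone determines $F^+(\theta,\cdot)$, by the following rule. Draw the curve driven by $F^-/\kappa$, take its driving function from the other end, and multiply by $\kappa$.
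\end{enumerate}
\end{theorem}

The global solution is constructed on the way; the substance of the theorem is in (1)--(4). In short, \emph{scattering is the reversal of Loewner chains, performed in each direction separately}. The incoming wave may be prescribed at will.

\begin{theorem}\label{waveop}
For any $F\in C_c^\infty(\T\times\R)$ there is a smooth positive solution on $\R^3$ with $|\partial(w-w^0)|\lesssim\jb m^{-1/2}$ and $F^-=F$. Its outgoing field is given by the rule of Theorem \ref{main}\,(4).
\end{theorem}

The last result is a nonlinear Plancherel formula. The \emph{Loewner energy} of a curve is half the Dirichlet integral of its driving function in Loewner time \cite{FS,W,RW}. In our notation it is $2\int(\partial_sW)^2ds$.

\begin{theorem}\label{energy}
In the conditions of Theorem \ref{main} put $\alpha=a_1/a_3$, $\beta=a_2/a_3$. The integral over a plane $t=\operatorname{const}$
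\[
\mathcal E=\int\Bigl(\frac{\alpha_z^2}\alpha+\frac{\beta_z^2}\beta+\frac{(\alpha\beta_z-\beta\alpha_z)^2}{\alpha\beta}\Bigr)\,d^2p
\]
does not depend on $t$, and for both signs
\[
\mathcal E=\int_0^{2\pi}\!\!\int_\R\frac{(\partial_sW^\pm)^2}{\sin^2(\theta/2)}\,ds\,d\theta .
\]
\end{theorem}

The energy $\mathcal E$ is quadratic in $\partial^2w$, and is invariant under the scaling $w(m)\mapsto c^{-1}w(cm)$.

\begin{remark}
Equations of type \eqref{abc} satisfy both null conditions, so small data give global solutions by Alinhac's theorem \cite{Al}; see \cite{FM}. For the closely related Pavlov equation (see \cite{DK}), Manakov and Santini \cite{MS} studied long-time behavior formally by inverse scattering. Grinevich, Santini and Wu \cite{GSW} justified that transform for small data, and Wu \cite{Wu} treated large data locally in time. Section \ref{sdirect} follows the scheme of \cite{GSW}: real first integrals, a Beltrami equation, and a Riemann problem with a shift. The use of holomorphic discs in real twistor theory comes from LeBrun and Mason \cite{LM}. The global theory of such discs for closed curves is due to \v Snirel'man \cite{Sh} and Forstneri\v c \cite{Fo}. What is needed here, beyond these works, is control of the discs as the point goes to infinity.
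\end{remark}

\begin{remark}
Gibbons and Tsarev \cite{GT} met the Loewner equation in special reductions of dispersionless systems. Here it governs the general solution. Wang \cite{W} proved that the Loewner energy does not change under reversal; see \cite{RW} for loops. Theorem \ref{energy} exhibits an average of this identity as conservation of energy. Conversely, her theorem says that our waves exchange no energy between directions. An integrand of the form $\alpha_z^2/\alpha$ also occurs in the Loewner--Kufarev energy of Viklund and Wang \cite{VW}. None of these results is used below. We make no claim about Cauchy data which merely have finite energy.
\end{remark}

\textbf{Plan}. Section \ref{sweb} recalls the web of a solution. Section \ref{sdiscs} introduces the discs bounded by an admissible family, and Section \ref{sest} estimates all of them at once. In Section \ref{ssol} the discs produce a solution. In Section \ref{sinf} they degenerate into slit maps, which gives the radiation fields. Section \ref{sdirect} attaches an admissible family to Cauchy data. Theorems \ref{main} and \ref{energy} are proved in Sections \ref{sscat} and \ref{sen}, and Theorem \ref{waveop} in the Appendix.

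\section{The web of a positive solution}\label{sweb}

Given a positive function $w$, put
\[
\omega_\theta=\sum_{j=1}^3a_jL_j(\theta)\,dx_j .
\]
Thus $\omega_{\theta_j}=a_j\,dx_j$ for $j\le3$, and $\omega_{\theta_4}=dw$. The first lemma is from \cite[\S3]{Z}.

\begin{lemma}\label{frob}
A positive $w$ solves \eqref{abc} iff $\omega_\theta\wedge d\omega_\theta=0$ for all real $\theta$.
\end{lemma}

\begin{proof}
Let $\theta\ne\theta_1,\dots,\theta_4$, and $c_j=A_jL_j(\theta)$. The coefficient of $\omega_\theta\wedge d\omega_\theta$ is $c_1c_2c_3$ times the cyclic sum of $(c_2^{-1}-c_3^{-1})w_xw_{yz}$. The vectors $(c_j^{-1})$ and $(1,1,1)$ are independent and orthogonal to $(A_j)$. So their cross product is a non-zero multiple of $(A_j)$.
\end{proof}

\begin{lemma}\label{roots}
For a real vector $v\ne0$ tangent to $N$, the quadratic polynomial $\lambda\,\omega_\lambda(v)$ has two simple roots on $\T$. Consequently, $\omega_\theta\wedge\omega_\theta'$ vanishes nowhere on $N$ for real $\theta$.
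\end{lemma}

\begin{proof}
Since $\sum v_j=0$, the real function $\omega_\theta(v)$ takes both signs among its values $a_jv_j$ at $\theta_1,\theta_2,\theta_3$. A common null vector of $\omega_\theta$ and $\omega'_\theta$ would give a double root.
\end{proof}

\begin{lemma}\label{unique}
Localized Cauchy data have at most one smooth positive solution. It equals $w^0$ for $|p|\ge R+|t|$.
\end{lemma}

\begin{proof}
The equation reads $a_1w_{yz}+a_2w_{xz}+a_3w_{xy}=0$. Its symbol is Lorentzian, and $dx,dy,dz$ are null covectors in the same half of the cone. So $dt$ is timelike, and all the $x_j$ are monotone along causal curves, which bounds the speed of propagation. The difference of two solutions satisfies a linear equation with this symbol, hence vanishes. The function $u=w-w^0$ satisfies
\[
u_{yz}+u_{xz}+u_{xy}+Aw_{yz}u_x+Bw_{xz}u_y+Cw_{xy}u_z=0,
\]
a linear equation with the principal part of the free wave equation. So its support spreads with speed at most $1$.
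\end{proof}

\section{Nonlinear Riemann problem on a family of curves}\label{sdiscs}

Until Section \ref{sdirect} fix an admissible family. The difference quotient
\[
c(\theta,\sigma,\tilde\sigma)=\frac{\gamma(\theta,\sigma)-\gamma(\theta,\tilde\sigma)}{\sigma-\tilde\sigma}
\]
is smooth and nowhere $0$ on $\T\times\R^2$, and tends to $1$ at infinity. Hence it has a smooth logarithm tending to $0$ at infinity. In particular, the tangent angle $\Theta=\Im\log\gamma_\sigma$ is single-valued. It vanishes for $\theta=\theta_1,\dots,\theta_4$, so $\kappa\Theta$ is smooth, and
\begin{equation}\label{Theta}
|\Theta|+|\kappa\Theta|+|\kappa\Theta_\sigma|\lesssim\jb\sigma^{-3/2}.
\end{equation}

For a real H\"older function $q$ on $\T$, the Schwarz integral
\[
\mathcal Sq(\vartheta)=\frac1{2\pi}\int_0^{2\pi}\cot\frac{\theta-\vartheta}2\;q(\theta)\,d\theta
\]
is holomorphic in $\D$ and has imaginary part $q$ on $\T$.

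\begin{definition}
A \emph{disc} is a function $\phi$, holomorphic in $\D$ except for at most a simple pole at $0$, of class $C^{1,1/2}$ up to $\T$, and such that
\[
\phi(\theta)=\gamma(\theta,\sigma(\theta)),\qquad\theta\in\R,
\]
for some real function $\sigma$. Its \emph{position} is the point with the coordinates $x_j=\phi(\theta_j)$, $j=1,2,3$. Put $h=\mathcal S\bigl(\Theta(\theta,\sigma(\theta))\bigr)$.
\end{definition}

If all the curves are $\R$, then by reflection the discs are the functions $\ell_m$. If the curves are analytic, a disc and its mirror image solve the problem $\sigma_-=g(\lambda,\sigma_+)$ of \cite{Z}, with $g$ built from the reflection in $\Gamma_\theta$. Gluing data supported on the real circle alone, such as ours, were asked for at the end of \cite[\S14]{Z}.

\begin{lemma}\label{reg}
Discs are smooth up to $\T$. A bound on $\phi'$ near an arc of $\T$ gives bounds on all higher derivatives near a smaller arc. The same holds for the functions $\nu\mapsto\phi(\theta_0+\rho\nu)$, uniformly in $0<\rho\le1$.
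\end{lemma}

\begin{proof}
We have $\phi'=\gamma_\theta+\gamma_\sigma\sigma'$ on $\T$. So $\sigma'$ is bounded, and
\[
\Im(e^{-i\Theta}\phi')=\Im(e^{-i\Theta}\gamma_\theta).
\]
This is a linear boundary problem for $\phi'$ whose coefficients are as regular as $\sigma$. By Privalov's theorem on Cauchy integrals, $\phi'$ locally lies in any H\"older class $C^{k,1/2}$ which contains $\sigma$. Iterate. The constants are uniform, since the derivatives of $\gamma$ and $1/\gamma_\sigma$ are bounded.
\end{proof}

\begin{lemma}\label{local}
Distinct discs have distinct positions. The discs near a given one form a smooth family parameterized by the position, and this family persists under small perturbations of $\gamma$. Moreover,
\begin{equation}\label{dphi}
\partial_j\phi=e^{h-h(\theta_j)}L_j .
\end{equation}
\end{lemma}

\begin{proof}
For two discs, $\phi-\tilde\phi=(\sigma-\tilde\sigma)\,c$ on $\T$. Hence the function $(\phi-\tilde\phi)\exp(-\mathcal S\arg c)$ is real on $\T$, and equals some $\ell_v$. If the positions agree, it has three zeros, so it vanishes.

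A function $\sigma\in C^{1,1/2}(\T,\R)$ defines a disc iff $\Pi\,\gamma(\theta,\sigma(\theta))=0$, where $\Pi$ retains the Fourier modes of index $\le-2$. Along a disc $\gamma_\sigma$ is $e^h$ times a positive function. So the linearized operator is $q\mapsto\Pi(e^hq)$, acting on real functions $q$. It is surjective: given $u=\Pi u$, take $q=2\Re\Pi(e^{-h}u)$. Its kernel consists of the functions $\ell_v$, which are freely determined by their values at $\theta_1,\theta_2,\theta_3$. Apply the implicit function theorem. Formula \eqref{dphi} follows from $\partial_j\phi(\theta_k)=\delta_{jk}$, since the numbers $h(\theta_k)$ are real.
\end{proof}

\section{Uniform estimates of discs}\label{sest}

Given a disc, put $\psi=\mathcal S(\Im\phi)$. Then $|\Im\psi|\lesssim1$, and $\phi-\psi$ is real on $\T$, so
\[
\phi=\ell_n+\psi
\]
for some point $n$. Let $r_n$ be the length of the spatial part of $n$, and put
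\[
\Lambda(\theta)=1+\sqrt{r_n}+|\ell_n'(\theta)|,\qquad\theta\in\R .
\]
Roughly, $\ell_n$ changes by $O(1)$ over the distance $1/\Lambda$. Note that $\Lambda$ has Lipschitz constant $r_n\le\Lambda^2$. In this section the constants do not depend on the disc.

\begin{proposition}\label{grad}
$|\psi'(\vartheta)|\lesssim\Lambda(\Re\vartheta)$ for $\Im\vartheta\ge0$.
\end{proposition}

\begin{proof}
Since $\psi'\to0$ as $\Im\vartheta\to\infty$, the ratio $|\psi'|/\Lambda$ attains its maximum. Suppose that for a sequence of discs $\phi_k$ the maxima tend to infinity, and are attained at points $\vartheta_k$ with real parts $\tau_k$. Put $\rho_k=1/|\psi_k'(\vartheta_k)|$. Then $\rho_k\Lambda_k(\tau_k)\to0$. Since $\Im\psi_k$ is bounded, $\Im\vartheta_k\lesssim\rho_k$.

Substitute $\vartheta=\tau_k+\rho_k\nu$. On bounded sets of $\nu$ we have $\Lambda_k(\Re\vartheta)/\Lambda_k(\tau_k)\to1$, and $\ell_{n_k}(\vartheta)-\ell_{n_k}(\tau_k)\to0$ with all derivatives. So the functions
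\[
u_k(\nu)=\phi_k(\tau_k+\rho_k\nu)-\Re\phi_k(\tau_k)
\]
have locally bounded derivatives on $\overline\HH$. By Lemma \ref{reg}, a subsequence converges in $C^1_{\rm loc}(\overline\HH)$ to a function $u$. It is not constant, since $|u'|=1$ somewhere. Its values lie in a horizontal strip. Also $u(\R)$ lies in a curve $\Gamma$, which is either $\R$ or a real translate of some $\Gamma_\theta$.

Let $U$ be either component of $\C\setminus\Gamma$. Take the Green function $G$ of $U$ with a pole outside the closed strip, and extend it by $0$. Then $G\circ u$ is a bounded subharmonic function on $\HH$ which vanishes on $\R$. By the Phragm\'en--Lindel\"of principle it is $0$, so $u$ omits $U$. Thus the open map $u$ takes values in $\Gamma$, a contradiction.
\end{proof}

\begin{lemma}\label{logm}
For $K\ge2$ and real $\theta$, let $J_K$ be the set of $\tau\in[\theta-\pi,\theta+\pi]$ such that $|\ell_n(\tau)|\le K$ and $|\tau-\theta|\ge1/\Lambda(\theta)$. Then
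\[
\int_{J_K}\frac{d\tau}{|\tau-\theta|}\lesssim\log K .
\]
\end{lemma}

\begin{proof}
The set $\{|\ell_n|\le K\}\subset\T$ consists of at most two arcs. Let $I$ be one of them. The Markov inequality for trigonometric polynomials of degree $1$ gives
\[
|I|\sup_I|\ell_n'|+|I|^2\sup_I|\ell_n''|\lesssim K .
\]
It is uniform in $I$, because these $3$-dimensional spaces, rescaled to $[0,1]$, form a compact family together with their limit, the quadratic polynomials. Since $r_n\le|\ell_n'|+|\ell_n''|$, we also get $|I|^2r_n\lesssim K$.

If the distance from $\theta$ to $I$ exceeds $|I|$, the arc contributes $O(1)$. Otherwise the inequalities above give $|I|\Lambda(\theta)\lesssim K$, and the arc contributes $O(\log K)$.
\end{proof}

\begin{proposition}\label{sup}
$|\psi|+|h|\lesssim1$ on $\overline\D$.
\end{proposition}

\begin{proof}
Let $Q$ be $\Im\gamma$ or $\Theta$, and let $q(\theta)=Q(\theta,\sigma(\theta))$. Then $|q|\lesssim\jb\phi^{-1/2}$, and $|q'|\lesssim\Lambda$ by Proposition \ref{grad}. Put $M=2+\sup|\psi|$. We estimate the principal value integral $\Re\mathcal Sq(\theta)$ for real $\theta$.

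For $|\tau-\theta|\le1/\Lambda(\theta)$ we have $\Lambda(\tau)\le2\Lambda(\theta)$, so this interval contributes $O(1)$. The set $J_{2M}$ contributes $O(\log M)$. On $J_{2^{k+1}M}\setminus J_{2^kM}$, $k\ge1$, we have $|q|\lesssim2^{-k/2}$, so this set contributes $O\bigl(2^{-k/2}\log(2^{k+1}M)\bigr)$. Altogether $|\mathcal Sq|\lesssim\log M$.

For $Q=\Im\gamma$ this reads $M\lesssim\log M$, so $M\lesssim1$. For $Q=\Theta$ it then bounds $h$.
\end{proof}

If $m$ is the position of the disc, then $\ell_m-\ell_n$ takes the values $\psi(\theta_j)$ at $\theta_1,\theta_2,\theta_3$. Therefore
\begin{equation}\label{close}
|m-n|\lesssim\sum_{j=1}^3|\psi(\theta_j)|\lesssim1,\qquad|\sigma(\theta)-\ell_m(\theta)|\lesssim1 .
\end{equation}
By \eqref{dphi}, also $|\partial_j\sigma(\theta)|\lesssim1$.

\section{The solution attached to a family of curves}\label{ssol}

\begin{theorem}\label{inverse}
Every $m\in\R^3$ is the position of exactly one disc $\phi_m$, with the boundary function $\sigma_m$. The function $w(m)=\phi_m(\theta_4)$ is a smooth positive solution of \eqref{abc}. For real $\theta$, the form $d\phi_m(\theta)$ on $\R^3$ is a nowhere zero multiple of $\omega_\theta$. Moreover,
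\begin{gather}
\log a_j(m)=-\frac{A_j}{2\pi}\int_0^{2\pi}(L_j\kappa\Theta)(\theta,\sigma_m(\theta))\,d\theta,\label{rep}\\
|\partial(w-w^0)|+|\partial^2w|\lesssim\jb m^{-1/2}.\label{decay}
\end{gather}
\end{theorem}

\begin{proof}
By Lemma \ref{local} the set of positions is open. It is closed, since by Section \ref{sest} and Lemma \ref{reg} the discs with bounded positions are bounded in $C^2(\T)$. It is not empty: as $t\to\infty$, the curves near the point $t\in\C$ converge smoothly to $\R$, so the constant $t$ can be perturbed into a disc. This proves the first statement.

Formula \eqref{dphi} at $\theta_4$ gives $a_j=e^{h(\theta_4)-h(\theta_j)}>0$. Hence $d\phi_m(\theta)=e^{h(\theta)-h(\theta_4)}\omega_\theta$. So $\omega_\theta\wedge d\omega_\theta=0$, and Lemma \ref{frob} applies.

Put $\delta_k=(\theta-\theta_k)/2$. The function $L_j$ is proportional to the product of $\sin\delta_k$ over $k\in\{1,2,3\}\setminus\{j\}$, and $A_j=1/L_j(\theta_4)$. Together with \eqref{kappa} this yields
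\begin{equation}\label{cot}
\cot\delta_j-\cot\delta_4=A_jL_j\kappa .
\end{equation}
Now \eqref{rep} is the Schwarz formula for $h(\theta_4)-h(\theta_j)$.

By \eqref{Theta} and \eqref{close}, both $\log a_j$ and its first derivatives are bounded by a multiple of $\int\jb{\ell_m}^{-3/2}d\theta$. This integral is $O(\jb m^{-1/2})$. Indeed, this is clear for $|t|\ge2|p|$, and otherwise one uses that the set $\{|\ell_m|\le K\}$ has length $O(\sqrt{K/|p|})$. Since $\partial_j(w-w^0)=(a_j-1)/A_j$, we get \eqref{decay}.
\end{proof}

\section{Discs at infinity and Loewner chains}\label{sinf}

The substitution $\gamma(\theta,\sigma)\mapsto-\gamma(\theta,-\sigma)$ replaces $w(m)$ by $-w(-m)$, $g_s^\pm$ by $-g_{-s}^\mp$, and $W^\pm(s)$ by $W^\mp(-s)$. So it is enough to treat the sign $+$, which we drop from the notation.

\begin{lemma}\label{slit}
Let $g$ be continuous on $\overline\HH$ and holomorphic in $\HH$, with $g(\R)\subset\Gamma_\theta$ and $g=\nu^2+s+o(1)$ at infinity. Then $g$ maps $\HH$ conformally onto the complement of a half-curve $\gamma(\theta,[\sigma,\infty))$. Given $\theta$ and $s$, there is at most one such $g$.
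\end{lemma}

\begin{proof}
The map $g$ is proper on $\overline\HH$, so $g(\R)$ is a half-curve of this form. Over its connected complement $g$ has a constant degree. The degree is $1$, as one sees at large negative values. Since $g$ is open and the complement is dense, $g$ is injective on $\HH$. It cannot send an interior point to the half-curve, for the points of the half-curve are also limits of values taken near $\R$.

Given two such maps, we may assume that $\tilde g(\HH)\subset g(\HH)$. Then $k=g^{-1}\circ\tilde g$ maps $\HH$ into $\HH$, and $k^2=\nu^2+o(1)$. So $k(iy)=iy+o(1/y)$ as $y\to\infty$. The Nevanlinna representation of $k$ now shows that $k(\nu)=\nu$.
\end{proof}

\begin{proposition}\label{limit}
The maps $g_s$ of Definition \ref{defdr} exist and satisfy \eqref{loewner}. If $g_s(\nu)=\gamma(\theta_0,\sigma_s(\nu))$ for real $\nu$, then
\begin{equation}\label{Wint}
W(\theta_0,s)=-\frac1\pi\int_\R\Theta(\theta_0,\sigma_s(\nu))\,d\nu .
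\end{equation}
Let $m=(s+r,re^{i\theta_0})$ and $\theta=\theta_0+\nu\sqrt{2/r}$. As $r\to\infty$,
\[
\phi_m(\theta)\to g_s(\nu),\qquad\partial_j\phi_m(\theta)\to L_j(\theta_0)\,\partial_sg_s(\nu),
\]
locally uniformly in $(\theta_0,s,\nu)\in\T\times\R\times\overline\HH$.
\end{proposition}

\begin{proof}
Take any sequence with $r\to\infty$ along which $\theta_0$ and $s$ converge. We have
\[
\ell_m(\theta)=s+r\bigl(1-\cos(\nu\sqrt{2/r})\bigr)\to s+\nu^2 .
\]
By \eqref{close}, on the period $|\theta-\theta_0|\le\pi$,
\begin{equation}\label{dom}
\jb{\sigma_m(\theta)}\gtrsim\jb\nu^2,\qquad\sqrt{2/r}\,\Lambda(\theta)\lesssim\jb\nu .
\end{equation}
The function $\Im\gamma$ vanishes at $\theta_j$, so $|\psi(\theta_j)|\lesssim\int\jb{\sigma_m}^{-1/2}d\theta\to0$. Hence $n-m\to0$. In the same way $h(\theta_j)\to0$.

By Propositions \ref{grad} and \ref{sup}, along a subsequence $\psi$ converges locally uniformly on $\overline\HH$ to a bounded function $\psi_\infty$ with $|\psi_\infty'|\lesssim\jb\nu$. So $\phi_m\to g=\nu^2+s+\psi_\infty$, and $g=\gamma(\theta_0,\sigma_s)$ on $\R$ for some function $\sigma_s$. By Lemma \ref{reg}, $g$ is smooth on $\overline\HH$.

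In the variable $\nu$, the boundary values $\Im\psi$ and $\Im h$ are locally uniformly Lipschitz. By \eqref{dom} they are dominated by $\jb\nu^{-1}$ and $\jb\nu^{-3}$. So we may pass to the limit in the Schwarz integrals, locally uniformly on $\overline\HH$:
\[
\psi_\infty(\nu)=\frac1\pi\int_\R\frac{\Im g(\mu)}{\mu-\nu}\,d\mu,\qquad
h\to h_\infty(\nu)=\frac1\pi\int_\R\frac{\Theta(\theta_0,\sigma_s(\mu))}{\mu-\nu}\,d\mu .
\]
The first density is $O(\jb\mu^{-1})$ and has derivative $O(\jb\mu)$. Splitting off the interval $|\mu-\nu|<\nu^{-2}$, we get $\psi_\infty=O(\log|\nu|/|\nu|)$ for large real $\nu$. Being bounded, $\psi_\infty$ tends to $0$ at infinity in all of $\overline\HH$. By Lemma \ref{slit}, $g=g_s$. The limit is thus independent of the subsequence, which gives the locally uniform convergence.

Put $E=e^{h_\infty}$. Both $E$ and $1/E$ are bounded. The function $g_s'/E$ is real on $\R$ and is $O(\jb\nu)$, so it is a real polynomial of degree at most $1$. Denote the right-hand side of \eqref{Wint} by $V$. Along the imaginary axis,
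\[
g_s'=2\nu+o(1),\qquad E=1+V/\nu+o(1/\nu).
\]
Therefore $g_s'=2(\nu-V)E$. The derivative $g_s'$ must vanish at the point where $\sigma_s$ is minimal, that is, at the preimage of the tip. Hence $V=W$.

Finally, \eqref{dphi} gives $\partial_j\phi_m\to L_j(\theta_0)E$. Since $\partial_t=\sum\partial_j$ and $\sum L_j=1$, we have $\partial_t\phi_m\to E$. Integrating in $s$ gives $\partial_sg_s=E$, which is \eqref{loewner}.
\end{proof}

\begin{corollary}\label{rad}
The solution of Theorem \ref{inverse} has the radiation fields $F^\pm=\kappa W^\pm$.
\end{corollary}

\begin{proof}
Put $F=-\frac1\pi\int(\kappa\Theta)(\theta_0,\sigma_s(\nu))\,d\nu$. This function is continuous, and equals $\kappa W$ off the poles of $\kappa$. Substitute $\theta=\theta_0+\nu\sqrt{2/r}$ in \eqref{rep}, and in the derivative of \eqref{rep} with respect to $x_k$. By \eqref{Theta} and \eqref{dom} the integrands are dominated by $\jb\nu^{-3}$. By Proposition \ref{limit}, $\sigma_m\to\sigma_s$ and $\partial_k\sigma_m\to L_k\partial_s\sigma_s$. So
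\[
\sqrt{2r}\,\log a_j\to A_jL_jF,\qquad\sqrt{2r}\,\partial_k\log a_j\to A_jL_jL_k\,\partial_sF .
\]
Since $a_j\to1$, these are the limits of Definition \ref{defrad}.
\end{proof}

\begin{lemma}\label{det}
Either of the functions $W^\pm(\theta,\cdot)$ determines $\Gamma_\theta$.
\end{lemma}

\begin{proof}
Let two chains $g_s$, $\tilde g_s$ have the same $W$. By \eqref{loewner} both are constant along the solutions of
\begin{equation}\label{ode}
\frac{d\nu}{ds}=-\frac1{2(\nu-W(s))},
\end{equation}
and these solutions stay in $\HH$ as $s$ grows. So the maps $\tilde g_s\circ g_s^{-1}$ extend each other. By Proposition \ref{sup}, $g_s-\nu^2-s$ is bounded uniformly in $s$. Hence the domains of these maps exhaust $\C$ as $s\to+\infty$. We get an injective entire function which is $\zeta+o(1)$ as $\zeta\to-\infty$, that is, the identity. Thus $g_s=\tilde g_s$. As $s\to-\infty$, the half-curves exhaust the curve.
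\end{proof}

\begin{remark}
For a nearly straight curve $\sigma+iY(\sigma)$, formula \eqref{Wint} gives to first order $W^\pm(s)=-\frac1\pi\int Y'(s\pm\nu^2)\,d\nu$. Up to sign, these two functions are Hilbert transforms of each other. This is the scattering law of free waves in the plane.
\end{remark}

\section{The curves attached to Cauchy data}\label{sdirect}

Fix localized Cauchy data. They determine the forms $\omega_\theta$ on $N$. For real $\theta$ use the Euclidean coordinates $\xi=\ell_m(\theta)$, $\tau=\ell_m'(\theta)$ on $N$. Then
\[
\ell_m(\theta+i\varepsilon)=\xi\cosh\varepsilon+i\tau\sinh\varepsilon .
\]

The kernel of $\omega_\theta$ is spanned by a nowhere zero vector field which equals $\partial_\tau$ for $|p|\ge R$. By the Poincar\'e--Bendixson theorem no half-orbit is bounded. So each orbit follows a line $\xi=\sigma_-$ for $\tau\le-R$, and a line $\xi=\sigma_+$ for $\tau\ge R$. This defines smooth functions $\sigma_\pm(\theta,p)$, and $\sigma_+=S_\theta(\sigma_-)$ for an increasing diffeomorphism $S_\theta$ of $\R$. It is smooth in $\theta$, and is the identity outside $[-R,R]$.

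For $\theta=\theta_1,\dots,\theta_4$ the functions $x,y,z,w$, respectively, are first integrals equal to $\xi$ for $|p|\ge R$. So they coincide with both $\sigma_-$ and $\sigma_+$, and $S_{\theta_j}$ is the identity.

\begin{lemma}[conformal welding]\label{weld}
There are unique conformal maps $f_\theta^\pm$ of $\pm\HH$ onto the two sides of a smooth curve such that $f^+_\theta\circ S_\theta=f^-_\theta$ on $\R$, and $f^\pm_\theta=\zeta+O(1/\zeta)$. They are smooth up to $\R$ and in $\theta$.
\end{lemma}

\begin{proof}
Join the identity to $S_\theta$ linearly. This isotopy is generated by a compactly supported time-dependent vector field on $\R$. By Borel's lemma, extend it to a compactly supported field on $\C$ whose $\bar\partial$-derivative is flat along $\R$, smoothly in $\theta$. The time-one map $\tilde S$ extends $S_\theta$. Its Beltrami coefficient in $\HH$, extended by $0$, is smooth. The solution $f=\zeta+O(1/\zeta)$ of the corresponding Beltrami equation is a diffeomorphism depending smoothly on $\theta$ \cite{AB}. Take $f^-=f$ and $f^+=f\circ\tilde S^{-1}$. Uniqueness follows from the theorems of Morera and Liouville.
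\end{proof}

Put $\gamma(\theta,\sigma)=f_\theta^-(\sigma)$. The two maps $f_\theta^\pm$ form one holomorphic function outside $[-R,R]$. Hence this family is admissible, and \eqref{symbol} holds with $1$ in place of $1/2$.

\begin{proposition}\label{initial}
For every $p\in N$, the function $\theta\mapsto\gamma(\theta,\sigma_-(\theta,p))$ is the boundary value of a disc.
\end{proposition}

\begin{proof}
For $\lambda\in\D$, Lemma \ref{roots} shows that $\lambda\omega_\lambda$ annihilates no real tangent vector of $N$. So it is proportional to $dp+\mu\,d\bar p$, where $\mu$ is holomorphic in $\lambda$, equals $\lambda^2$ for $|p|\ge R$, and satisfies $\sup_p|\mu|<1$. By \cite{AB} there is a homeomorphic solution of this Beltrami equation, holomorphic in $\lambda$. For $|p|>R$ it is a univalent function of $\lambda\ell_m(\lambda)$, so we may normalize it to be $\lambda\ell_m(\lambda)+o(1)$ at infinity. Write it as $\lambda\Phi(\lambda,p)$. We will show that
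\begin{equation}\label{bv}
\Phi(\theta+i\varepsilon,p)\to\gamma(\theta,\sigma_-(\theta,p)),\qquad\varepsilon\to+0,
\end{equation}
uniformly in $\theta$. Since the limit is smooth in $\theta$, this proves the proposition.

Let $T$ be the time along the orbits, normalized by $T=\tau$ for $\tau\le-R$. For $\tau\ge R$ we have $T=\tau+\delta(\sigma_-)$, where $\delta$ has compact support. Put $\tilde\tau=T-\chi(T)\delta(\sigma_-)$, where $\chi$ vanishes for $T\le-R$ and rises to $1$ so slowly that $|\chi'\delta|<1$. Then $(\sigma_\pm,\tilde\tau)$ are global coordinate systems on $N$, smooth in $\theta$. Outside a compact set $K$ we have $\tilde\tau=\tau$, and $\sigma_\pm=\xi$ where $\pm\tau\ge0$. Define a homeomorphism $\Psi\colon N\to\C$ by
\[
\Psi=\cosh\varepsilon\cdot f_\theta^\pm(\sigma_\pm+i\tilde\tau\tanh\varepsilon)\qquad\text{where }\pm\tilde\tau\ge0 .
\]
Outside $K$ it is a holomorphic function of $\ell_m(\theta+i\varepsilon)$, with the same normalization as $\Phi(\theta+i\varepsilon,\cdot)$.

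On $K$, expand $\omega_{\theta+i\varepsilon}=\omega_\theta+i\varepsilon\omega_\theta'+O(\varepsilon^2)$ in the coframe $(d\sigma_\pm,\ \tanh\varepsilon\,d\tilde\tau)$. Its components are $b_1+O(\varepsilon)$ and $ib_2+O(\varepsilon)$, where
\[
\omega_\theta=b_1\,d\sigma_\pm,\qquad\omega_\theta\wedge\omega_\theta'=b_1b_2\,d\sigma_\pm\wedge d\tilde\tau .
\]
By Lemma \ref{roots}, $b_1$ and $b_2$ vanish nowhere. They are positive, since they are so far away.

Hence the maps $\Phi\circ\Psi^{-1}=\zeta+o(1)$ are quasiconformal with a dilatation bounded independently of $\theta$ and of small $\varepsilon$. They are conformal outside $\Psi(K)$, which is a set of area $O(\varepsilon)$ in a fixed disc. Such maps form a normal family, and every limit as $\varepsilon\to0$ is conformal, hence is the identity \cite[Ch.~5]{AIM}. Since $\Psi\to f_\theta^-(\sigma_-)$, we obtain \eqref{bv}.
\end{proof}

\begin{corollary}\label{cauchy}
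The solution $\tilde w$ which Theorem \ref{inverse} attaches to this family has the given Cauchy data.
\end{corollary}

\begin{proof}
The disc of Proposition \ref{initial} takes the values $x,y,z,w$ at $\theta_1,\dots,\theta_4$. So it is $\phi_{(0,p)}$, and $\tilde w=w$ on $N$. On $N$, the form $d\phi_m(\theta)$ is a non-zero multiple of both $\omega_\theta$ and $\tilde\omega_\theta$. Evaluating on $\partial_j-\partial_k$, we see that $a_jL_j-a_kL_k$ and $\tilde a_jL_j-\tilde a_kL_k$ have the same two zeros. Hence $a_j/a_k=\tilde a_j/\tilde a_k$, and $d\tilde w$ is proportional to $dw$ at the points of $N$. The factor is $1$, since the restrictions of these forms to $N$ are equal and non-zero.
\end{proof}

\section{Scattering}\label{sscat}

We use the following standard fact about free waves (Friedlander \cite{Fr}; see also \cite{CL}). For any $G\in L^2(\T\times\R)$ there is a unique finite-energy solution $u$ of $u_{tt}=\Delta_pu$, up to a constant, such that
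\begin{equation}\label{free}
\bigl\|\partial_ju(t,re^{i\theta})-(2r)^{-1/2}L_j(\theta)\,G(\theta,t-r)\bigr\|_{L^2(\R^2)}\to0,\qquad t\to+\infty .
\end{equation}
The energy of $u$ is a constant multiple of $\|G\|^2_{L^2}$. A translation of $u$ by a vector $v$ shifts $s$ by $\ell_v(\theta)$. So if $\partial_sG\in L^2$, then $\partial_ku$ is the solution which corresponds to $L_k\partial_sG$.

\begin{proof}[Proof of Theorem \ref{main}]
By Corollary \ref{cauchy} and Lemma \ref{unique}, $w$ is the solution attached to the family of Section \ref{sdirect}. Corollary \ref{rad} gives (2), and Lemma \ref{det} then gives (4).

For this family \eqref{Theta} holds with the exponent $2$. So \eqref{rep} bounds the left-hand side of (1) by a multiple of $\int\jb{\ell_m}^{-2}d\theta$. Let $t\ge0$, $p=re^{i\theta_0}$, and $s=t-r$. By Lemma \ref{unique} we may assume that $s\ge-R$. Then $\jb{\ell_m(\theta)}\gtrsim\jb s+r(\theta-\theta_0)^2$ for $|\theta-\theta_0|\le\pi$. Hence the integral is
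\[
\lesssim\min\bigl(\jb s^{-2},\ r^{-1/2}\jb s^{-3/2}\bigr)\lesssim\jb t^{-1/2}\jb s^{-3/2}.
\]
This proves (1) for $t\ge0$.

Consequently the functions $\sqrt{2r}\,\partial_j(w-w^0)$ and $\sqrt{2r}\,\partial_j\partial_kw$ are $O(\jb s^{-3/2})$, uniformly in $t\ge0$. So are their limits, and thus $F^+$ and $\partial_sF^+$ lie in $L^2$. The area element is $r\,ds\,d\theta$. By dominated convergence, \eqref{free} holds for $w-w^0$ with $G=F^+$, and for $\partial_kw$, less its constant value at infinity, with $G=L_k\partial_sF^+$. This proves (3) for $t\to+\infty$. Negative times are symmetric.
\end{proof}

\section{Energy}\label{sen}

\begin{proof}[Proof of Theorem \ref{energy}]
Put $D=\alpha\beta_z-\beta\alpha_z$ and $k=L_3/L_1$. Then $L_3/L_2=-1-k$, and $\omega_\theta$ is proportional to
\[
dz+\frac\alpha k\,dx-\frac\beta{1+k}\,dy .
\]
Its integrability reads $k\beta_x+(1+k)\alpha_y=D$. This holds for a continuum of values of $k$, so $\alpha_y=D$ and $\beta_x=-D$. Using $\beta_z/\beta-\alpha_z/\alpha=D/(\alpha\beta)$, we get
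\[
\partial_x\frac{\beta_z^2}\beta+\partial_y\frac{\alpha_z^2}\alpha
=2D_z\Bigl(\frac{\alpha_z}\alpha-\frac{\beta_z}\beta\Bigr)+D\Bigl(\frac{\beta_z^2}{\beta^2}-\frac{\alpha_z^2}{\alpha^2}\Bigr)
=-\partial_z\frac{D^2}{\alpha\beta}.
\]
Thus the current $\bigl(\beta_z^2/\beta,\ \alpha_z^2/\alpha,\ D^2/(\alpha\beta)\bigr)$ is divergence-free. It has compact support in each plane $t=\operatorname{const}$. Its $t$-component is one third of the integrand $e$ of $\mathcal E$. So $\mathcal E$ is conserved.

By Corollary \ref{rad} and \eqref{cot}, in the limit of Definition \ref{defrad} we have $a_j\to1$ and
\[
\sqrt{2r}\,\partial_za_j\to L_3\,(\cot\delta_j-\cot\delta_4)\,\partial_sW^\pm .
\]
Therefore
\[
2re\to L_3^2\sum_{j<k\le3}(\cot\delta_j-\cot\delta_k)^2\,(\partial_sW^\pm)^2=\frac{2\,(\partial_sW^\pm)^2}{\sin^2(\theta/2)} .
\]
Here we used the identities
\[
(\cot\delta_j-\cot\delta_k)^2=\frac{3}{4\sin^2\delta_j\sin^2\delta_k},\quad
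\sum_{j=1}^3\sin^2\delta_j=\frac32,\quad
L_3=\frac43\sin\delta_1\sin\delta_2 .
\]
By Theorem \ref{main}\,(1), $re\lesssim\jb s^{-3}$. So we may let $t\to\pm\infty$ in $\mathcal E=\iint re\,ds\,d\theta$.
\end{proof}

\section{Appendix on curves with prescribed driving functions}

\begin{lemma}\label{draw}
Let $W\in C_c^\infty(\T\times\R)$ vanish for $\theta=\theta_1,\dots,\theta_4$. Then $W=W^+$ for some admissible family.
\end{lemma}

\begin{proof}
Let $W=0$ for $|s|\ge S$, and fix $\theta$. Put $g_s=\nu^2+s$ for $s\ge S$, and continue $g_s$ to smaller $s$ by \eqref{loewner}. Then $\sqrt{g_s-S}$ is the usual chordal Loewner map into $\HH$ at the time $(S-s)/4$. A smooth driving function generates a simple slit \cite{Li}. So $g_s$ maps $\HH$ onto the complement of a simple half-curve with the tip $\gamma(\theta,s)=g_s(W(s))$. Along the solutions of \eqref{ode},
\[
\frac d{ds}(\nu^2+s)=-\frac W{\nu-W}.
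\]
Hence $g_s=\nu^2+s+O(1/\nu)$, with a convergent Laurent expansion at infinity which is smooth in $\theta$.

We have $\gamma(\theta,\sigma)=\sigma$ if $\sigma\ge S$ or $\theta=\theta_j$. For $\sigma\le-S$ we have $\gamma(\theta,\sigma)=g_{-S}(i\sqrt{-S-\sigma})$. This gives \eqref{symbol} for large $|\sigma|$. It remains to show that $\gamma$ is smooth in $(\theta,\sigma)$ and that $\gamma_\sigma\ne0$.

The point $\gamma(\theta,\sigma)$ is the eventual value of $\nu^2+s$ on the solution of \eqref{ode} which enters $\HH$ from $W(\sigma)$ at the time $\sigma$. Write $s=\sigma+u^2$ and $\nu=W(s)+iu\,y(u)$. With $\dot W=\partial_sW$, equation \eqref{ode} becomes
\[
y(u)^2=1+4iu\int_0^1\tau^2\,\dot W(\sigma+u^2\tau^2)\,y(u\tau)\,d\tau .
\]
For small $u_0$ this is a contraction in a neighborhood of $y=1$ in $C[0,u_0]$, and it depends smoothly on $(\theta,\sigma)$. So $y$ depends smoothly on $(\theta,\sigma)$. For $u>0$ the solution lies in $\HH$, where \eqref{ode} is regular. Hence $\gamma$ is smooth.

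By \eqref{ode}, $\partial_u(iuy)=i/y+O(u)$. So at a fixed $s$ close to $\sigma$ we have $\partial_\sigma\nu=-i/(2uy)+O(1)\ne0$. The flow of \eqref{ode} is conformal, so $\partial_\sigma\nu\ne0$ for all later $s$. For large $s$ we get $\gamma_\sigma=2\nu\,\partial_\sigma\nu\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{waveop}]
By \eqref{kappa}, the function $F/\kappa$ is smooth and vanishes for $\theta=\theta_1,\dots,\theta_4$. By Lemma \ref{draw} and the symmetry of Section \ref{sinf}, it is the driving function $W^-$ of an admissible family. Apply Theorem \ref{inverse} and Corollary \ref{rad}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} L. Ahlfors and L. Bers, \emph{Riemann's mapping theorem for variable metrics}, Ann. of Math. \textbf{72} (1960).

\bibitem{Al} S. Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. \textbf{145} (2001).

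\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

\bibitem{CL} R. C\^ote and C. Laurent, \emph{Concentration close to the cone for linear waves}, Rev. Mat. Iberoam. \textbf{40} (2024).

\bibitem{DK} M. Dunajski and W. Kry\'nski, \emph{Einstein--Weyl geometry, dispersionless Hirota equation and Veronese webs}, arXiv:1301.0621.

\bibitem{FM} E. V. Ferapontov and J. Moss, \emph{Linearly degenerate PDEs and quadratic line complexes}, arXiv:1204.2777.

\bibitem{Fo} F. Forstneri\v c, \emph{Polynomial hulls of sets fibered over the circle}, Indiana Univ. Math. J. \textbf{37} (1988).

\bibitem{Fr} F. G. Friedlander, \emph{Radiation fields and hyperbolic scattering theory}, Math. Proc. Cambridge Philos. Soc. \textbf{88} (1980).

\bibitem{FS} P. K. Friz and A. Shekhar, \emph{On the existence of SLE trace: finite energy drivers and non-constant $\kappa$}, Probab. Theory Related Fields \textbf{169} (2017).

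\bibitem{GT} J. Gibbons and S. P. Tsarev, \emph{Conformal maps and reductions of the Benney equations}, Phys. Lett. A \textbf{258} (1999).

\bibitem{GSW} P. G. Grinevich, P. M. Santini and D. Wu, \emph{The Cauchy problem for the Pavlov equation}, arXiv:1310.5834.

\bibitem{LM} C. LeBrun and L. J. Mason, \emph{The Einstein--Weyl equations, scattering maps, and holomorphic disks}, arXiv:0806.3761.

\bibitem{Li} J. Lind, \emph{A sharp condition for the Loewner equation to generate slits}, Ann. Acad. Sci. Fenn. Math. \textbf{30} (2005).

\bibitem{MS} S. V. Manakov and P. M. Santini, \emph{On the solutions of the second heavenly and Pavlov equations}, J. Phys. A \textbf{42} (2009).

\bibitem{RW} S. Rohde and Y. Wang, \emph{The Loewner energy of loops and regularity of driving functions}, Int. Math. Res. Not. (2021).

\bibitem{Sh} A. I. \v Snirel'man, \emph{The degree of a quasi-ruled mapping and the nonlinear Hilbert problem}, Mat. Sb. \textbf{89} (1972).

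\bibitem{VW} F. Viklund and Y. Wang, \emph{The Loewner--Kufarev energy and foliations by Weil--Petersson quasicircles}, Proc. London Math. Soc. \textbf{128} (2024).

\bibitem{W} Y. Wang, \emph{The energy of a deterministic Loewner chain: reversibility and interpretation via $\mathrm{SLE}_{0+}$}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem{Wu} D. Wu, \emph{The Cauchy problem for the Pavlov equation with large data}, arXiv:1501.05780.

\bibitem{Z} I. Zakharevich, \emph{Nonlinear wave equation, nonlinear Riemann problem, and the twistor transform of Veronese webs}, arXiv:math-ph/0006001.

\end{thebibliography}
\end{document}
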